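\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\d{{\partial}}
\def\e{\varepsilon}
\def\si{{\sigma}}
\def\O{\mathcal O}
\def\G{\mathcal G}
\def\E{\mathcal E}
\def\bj{{\bf j}}
\def\be{{\bf e}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\DIV}{div}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{hyp}{Assumptions}
\theoremstyle{definition}
\newtheorem*{nota}{Notation}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Failure of scattering in $\Sigma$]{Geometric optics and failure of
scattering in $\Sigma$ for defocusing short range Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
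We study the defocusing Schr\"odinger equation with nonlinearity
$|u|^{2\si}u$ on $\R^n$, for $n\ge3$ and $1/n<\si<2/(n+2)$. Solutions with
data in $\Sigma=H^1\cap\mathcal F H^1$ are known to have an asymptotic state
in $L^2$. We show that this state need not belong to $\Sigma$, even for
arbitrarily small data, and that a generic element of $\Sigma$ is the
asymptotic state of no solution in $\Sigma$. The exponent $2/(n+2)$ is sharp
for both statements. The cause is a semi-classical instability which takes
place at infinite time.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $u$ solve the defocusing equation
\begin{equation}\label{eq:nls}
i\d_t u+\frac12\Delta u=|u|^{2\si}u\quad;\quad u(0,x)=u_0(x),
\end{equation}
where $x\in\R^n$, $1/n<\si<2/n$, and $u_0$ belongs to
\[
\Sigma=\left\{f\ ;\ \|f\|_\Sigma:=\|f\|_{L^2}+\|\nabla f\|_{L^2}
+\|xf\|_{L^2}<\infty\right\}.
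\]
Then $u\in C(\R;\Sigma)$, and by a theorem of Y.~Tsutsumi and K.~Yajima
\cite{TY}, there is a unique \emph{asymptotic state} $u_+\in L^2$ such that
\begin{equation}\label{eq:scatt}
e^{-i\frac t2\Delta}u(t)\to u_+\quad\text{in }L^2,\quad\text{as }t\to+\infty .
\end{equation}
A scattering theory in $\Sigma$ asks for two more properties. The first is
\emph{asymptotic completeness}: $u_+\in\Sigma$, and \eqref{eq:scatt} holds in
$\Sigma$. The second is the \emph{existence of the wave operator}: every
$u_+\in\Sigma$ arises in this way from some $u_0\in\Sigma$. Whether they hold
for all short range powers is a classical question (see the discussions in
\cite[Chapter~7]{Caz} and \cite{BGTV}). We show that both are false in every
dimension $n\ge3$. For example, they fail on $\R^3$ for the nonlinearity
$|u|^{3/4}u$, in every neighborhood of the origin.

The starting point is an idea of R.~Carles \cite{Ca}. In super-critical
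geometric optics, a small perturbation of the amplitude produces a large
perturbation of the phase, on time scales where the dynamics is described by
the compressible Euler equation. A scaling argument then turns the creation
of oscillations into a loss of regularity for an equation with no small
parameter \cite[Appendix~C]{Ca}. We make this mechanism act at $t=+\infty$,
where regularity is replaced by decay in space.

\begin{hyp}
In all our statements, $n\ge3$ and
$\displaystyle \frac1n<\si<\frac2{n+2}$.
\end{hyp}

\begin{nota}
We set $F(z)=|z|^{2\si}z$ and
\[
\theta=n\si\in\,]1,2[,\qquad \beta=\frac{2-\theta}{4}\in\,]0,1/4[,\qquad
\nu=\beta\Big(\frac2\theta-1\Big)\in\,]0,1/4[.
\]
Observe that $2\si<1$. The relation $a\lesssim b$ means $a\le Cb$, with $C$
independent of the variables and of the small parameters. We write
$a\approx b$ when $a\lesssim b\lesssim a$.
\end{nota}

\begin{theo}\label{theo:loss}
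Let
\[
\gamma=\frac{(2-n\si)^2\,\big(2-(n+2)\si\big)}{8n\si}>0 .
\]
For every $\delta>0$, there exists $u_0\in\Sigma$ with
$\|u_0\|_\Sigma\le\delta$ whose asymptotic state has a compactly supported
Fourier transform and satisfies
\[
|x|^m u_+\notin L^2(\R^n),\quad\forall m>\frac1{1+\gamma}.
\]
For these $m$, $\big\||x|^me^{-i\frac t2\Delta}u(t)\big\|_{L^2}\to\infty$ as
$t\to+\infty$. In particular $u_+\notin\Sigma$, and
$\|(x+it\nabla)u(t)\|_{L^2}\to\infty$.
\end{theo}

Decay is also lost in the opposite direction of time. For $m\ge1$, let
$\Sigma^m$ be the Banach space $\{f\in H^1\,;\,|x|^mf\in L^2\}$, so that
$\Sigma^1=\Sigma$.

\begin{theo}\label{theo:wave}
Let $1\le m<\frac{2}{(n+2)\si}$. There is a dense $G_\delta$ subset of
$\Sigma^m$ such that, for $u_+$ in this set, no solution $u\in C(\R;\Sigma)$
of \eqref{eq:nls} satisfies \eqref{eq:scatt}.
\end{theo}

\begin{rema}
The exponent $2/(n+2)$ cannot be increased in either theorem. For $n\ge3$ and
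$2/(n+2)<\si<2/n$, T.~Cazenave and F.~Weissler \cite{CW} proved that small
data in $\Sigma$ scatter in $\Sigma$, and that the wave operator is defined on
all of $\Sigma$. For the endpoint, see \cite{NO}. At the other end of our
range, \eqref{eq:scatt} itself fails when $\si\le1/n$ \cite{Barab}.
\end{rema}

\begin{rema}
Asymptotic completeness in $\Sigma$ for \emph{large} data is known when
\[
\si\ge\si_0(n)=\frac{2-n+\sqrt{n^2+12n+4}}{4n},
\]
see \cite{GV,Ts85,HT,CW,NO}. We do not decide that question for
$2/(n+2)\le\si<\si_0(n)$, nor in dimensions one and two. We do not claim that
the value of $\gamma$ is optimal.
\end{rema}

Several positive results are available in our range of powers. N.~Burq,
V.~Georgiev, N.~Tzvetkov and N.~Visciglia \cite{BGTV} proved that
\eqref{eq:scatt} holds in $H^1$. By Theorem~\ref{theo:loss}, the weight cannot
be added to their conclusion. K.~Nakanishi \cite{Nak} proved that every
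$u_+\in H^1$ is the asymptotic state of an $H^1$ solution. By
Theorem~\ref{theo:wave}, this solution is generically not in $\Sigma$ when
$u_+\in\Sigma$. Wave operators for states with more decay are constructed, for
some powers, in \cite{GOV,NO}, and a class of non-vanishing data which do
scatter in $\Sigma$ is exhibited in \cite{CN}.

The negative results we know of are of a different kind. For the
\emph{focusing} equation with $\si<2/(n+2)$, there are standing waves which
are small in $\Sigma$ (see \cite{CW,Caz}). Equation \eqref{eq:nls} has no
such solutions. For \eqref{eq:nls}, G.~E.~Lee \cite{Lee} showed that the
scattering maps have limited smoothness in the $L^2$ topology. As far as we
know, no solution of a defocusing short range equation \eqref{eq:nls} was
known to leave $\Sigma$ at infinite time.

Besides \cite{Ca}, we borrow the following tools. The modulated energy goes
back to Y.~Brenier \cite{Brenier}. It was adapted to the nonlinear
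Schr\"odinger equation in \cite{LZ}, and used to prove a loss of regularity in
\cite{AC}. Infinitely many bubbles are superposed in a single solution in
\cite{Lebeau} and \cite{CG}. Theorem~\ref{theo:wave} uses the Morawetz
identity of \cite{LS}. In contrast with these works on loss of regularity,
Theorem~\ref{theo:loss} requires the inflation of a quantity controlled by the
(pseudo-conformal) energy. We obtain it from a bubble with two scales, which
carries a sound wave.

Section~\ref{sec:conf} reduces both problems to a semi-classical equation
near time zero. The mechanism is described in Section~\ref{sec:formal}.
Theorems~\ref{theo:loss} and~\ref{theo:wave} are proved in
Sections~\ref{sec:loss} and~\ref{sec:wave}. An appendix provides the
approximate solutions needed in Section~\ref{sec:wave}.

\section{Large time behavior as a semi-classical problem}\label{sec:conf}

\subsection{Conformal transform}
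We use the standard Cauchy theory (\cite{GV,Ts87}; see \cite{Caz}). Equation
\eqref{eq:nls} defines a global continuous flow on $L^2$ and on $\Sigma$. For
data in $\Sigma$, the functions $u$, $\nabla u$ and $xu$ belong to the
Strichartz spaces locally in time, and the usual conservation laws hold.
Define $v$ by
\begin{equation}\label{eq:conf}
u(t,x)=\frac{1}{(it)^{n/2}}\,e^{i\frac{|x|^2}{2t}}\,
\overline v\Big(\frac1t,\frac xt\Big),\quad t\ge1 .
\end{equation}
Then $v=v(s,y)$ satisfies
\begin{equation}\label{eq:v}
i\d_sv+\frac12\Delta v=g(s)F(v),\qquad g(s)=s^{\theta-2},\quad 0<s\le1 .
\end{equation}
The function $g$ is decreasing and integrable on $]0,1]$. By a \emph{solution}
of \eqref{eq:v} we always mean a function $v\in C(]0,1];\Sigma)$ obtained in
this way. For each $s\in\,]0,1]$, the map $u_0\mapsto v(s)$ is a homeomorphism
of $\Sigma$ which fixes $0$. Moreover,
\begin{equation}\label{eq:dict}
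e^{-i\frac t2\Delta}u(t)=e^{-i\frac{|x|^2}{2t}}\,
\mathcal F^{-1}\big(\overline v(1/t)\big),
\end{equation}
where $\mathcal F$ is the unitary Fourier transform. So \eqref{eq:scatt} says
that $v(s)$ converges in $L^2$ as $s\to0$ to
\[
v(0):=\overline{\mathcal F u_+}.
\]

Let $\rho=|v|^2$, $\bj=\IM(\overline v\nabla v)$ and
$\Pi(\rho)=\frac{\si}{\si+1}\rho^{\si+1}$. The norm $\|v(s)\|_{L^2}$ is
constant, and in the sense of distributions,
\begin{equation}\label{eq:local}
\d_s\rho+\DIV\bj=0\quad;\quad
\d_s\bj+\DIV\RE(\nabla v\otimes\nabla\overline v)+g\nabla\Pi(\rho)
=\frac14\nabla\Delta\rho .
\end{equation}
The pseudo-conformal law reads
\begin{equation}\label{eq:energy}
E'(s)=\frac{g'(s)}{\si+1}\int\rho^{\si+1},\quad\text{where }
E(s)=\frac12\|\nabla v\|_{L^2}^2+\frac{g(s)}{\si+1}\int\rho^{\si+1}.
\end{equation}
Hence $s^{2-\theta}E(s)$ is non-decreasing. Since also
$\big|\frac d{ds}\|yv\|_{L^2}\big|\le\|\nabla v\|_{L^2}$, we get, for
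$0<s\le1$,
\begin{equation}\label{eq:apriori}
\|\nabla v(s)\|_{L^2}\le s^{\frac\theta2-1}\sqrt{2E(1)}\quad;\quad
\big|\|yv(s)\|_{L^2}-\|yv(1)\|_{L^2}\big|\le3\sqrt{E(1)} .
\end{equation}

\begin{lem}\label{lem:compact}
Let $v_N$ be solutions of \eqref{eq:v} with $\|v_N(1)\|_\Sigma\le M$. Suppose
that $v_N(s_N)\to\varphi$ in $L^2$, where $0\le s_N\to0$. Then there is a
solution $v$ with $\|v(1)\|_\Sigma\le M$ and $v(0)=\varphi$.
\end{lem}

\begin{proof}
Along a subsequence, $v_N(1)$ converges weakly in $\Sigma$ and strongly in
$L^2$. Let $v$ be the solution whose value at $s=1$ is the limit. The flow is
continuous on $L^2$, so $v_N(s)\to v(s)$ in $L^2$ for each $s>0$. In particular
$\|v(s)\|_{L^2}=\|\varphi\|_{L^2}$. For $f\in C_c^\infty(\R^n)$,
\eqref{eq:v} and the inequality $2\si+1\le2$ give
$|\frac d{ds}\langle v_N,f\rangle|\le C(M,f)g(s)$. Integrating from $s_N$ to
$s$ and letting $N\to\infty$, we find
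$|\langle v(s)-\varphi,f\rangle|\lesssim s^{\theta-1}$. Thus $v(s)$ converges
weakly to $\varphi$ as $s\to0$, and strongly because the norms agree.
\end{proof}

\subsection{Scaling}
Set $\kappa=\frac2\si-n-2$, which is positive by assumption. To
$h,\e\in\,]0,1/2]$ we associate a radius $r$, a time $T$, a frequency $k$ and
an amplitude $A$:
\begin{equation}\label{eq:param}
r=\big(\e^2h^{n+2}\big)^{1/\kappa},\quad T=hr^2,\quad k=\frac1{hr},\quad
A^{2\si}=\frac{1}{hT^{\theta-1}} .
\end{equation}
Then $r,T\le1$, $A^2=h^{-n}r^{2/\si-2n}$, and
\begin{equation}\label{eq:rel}
kT=r\quad;\quad g(T)A^{2\si}=k^2\quad;\quad A^2r^nk^2=\e^2 .
\end{equation}
If $v(s,y)=A\psi(s/T,y/r)$, then $\psi=\psi(\tau,z)$ solves
\begin{equation}\label{eq:semi}
ih\d_\tau\psi+\frac{h^2}2\Delta\psi=\tau^{\theta-2}|\psi|^{2\si}\psi ,
\end{equation}
and $\|\nabla v\|_{L^2}=\e\|h\nabla\psi\|_{L^2}$. This is the equation of
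\cite[\S3.4]{Ca} for a power nonlinearity, with a coefficient which is now
unbounded as $\tau\to0$. The condition $\kappa>0$ allows us to send $h$ and
the energy $\e^2$ to zero together, on a shrinking region of space-time.

\section{Loss of decay: formal computations}\label{sec:formal}

This section is heuristic, except for Lemma~\ref{lem:ode}, which is the only
part used later.

\subsection{One scale}
Seek $\psi\sim Q^{1/2\si}e^{i\phi/h}$ in \eqref{eq:semi}, and let
$U=\nabla\phi$. At leading order we obtain the Euler system
$\E_0=\E_1=0$, where
\begin{equation}\label{eq:euler}
\begin{aligned}
\E_0(Q,U)&=\d_\tau Q+U\cdot\nabla Q+\si Q\DIV U,\\
\E_1(Q,U)&=\d_\tau U+U\cdot\nabla U+g(\tau)\nabla Q .
\end{aligned}
\end{equation}
If $\phi=0$ at $\tau=0$, the pressure creates a velocity of order one. So
$\|\nabla v\|_{L^2}$ grows from $\e h$ to $\e$ as $\tau$ \emph{increases}. This
is the phenomenon of \cite[Appendix~C]{Ca}, and it suggests
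Theorem~\ref{theo:wave}.

For Theorem~\ref{theo:loss} we need a large gradient at $\tau=0$, and a small
energy at later times. Since $g$ is integrable, a smooth solution of the Euler
system which is independent of $h$ does not provide this.

\subsection{Two scales}
Where $Q\equiv1$ and $U\equiv0$, add a sound wave of wavelength $h$:
\[
Q=1+p(\tau)\cos\frac{z_1}h\quad;\quad U=q(\tau)\sin\frac{z_1}h\,\be,\qquad
\be=(1,0,\dots,0).
\]
The linearized system is
\begin{equation}\label{eq:pq}
p'=-\frac\si h\,q\quad;\quad q'=\frac{\tau^{\theta-2}}h\,p .
\end{equation}
The second equation converts a perturbation of the amplitude into a
perturbation of the phase, as in \cite{Ca}. As $\tau$ decreases, the speed of
sound, of order $\tau^{-2\beta}$, goes to infinity. The energy of the wave
grows in proportion, until the oscillations in time stop, at
$\tau\approx h^{2/\theta}$.

\begin{lem}\label{lem:ode}
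Let $(p,q)$ solve \eqref{eq:pq} with $p(0)=0$ and $q(0)=\e h^{-\nu}$. Then
\[
|q(\tau)|+\tau^{-2\beta}|p(\tau)|\lesssim\e\Big(\frac h\tau\Big)^\beta,
\quad\forall\tau>0 .
\]
\end{lem}

\begin{proof}
The coefficients are integrable near $0$, so the solution is well defined. Let
$\tau_*=h^{2/\theta}$ and $\xi=\tau/\tau_*$. Write $q=q(0)\,{\tt q}(\xi)$ and
$p=q(0)\tau_*^{2\beta}\,{\tt p}(\xi)$. Then
\[
{\tt p}'=-\si{\tt q},\quad{\tt q}'=\xi^{-4\beta}{\tt p}\quad;\quad
{\tt p}(0)=0,\quad{\tt q}(0)=1 .
\]
The function $Y=\si{\tt q}^2+\xi^{-4\beta}{\tt p}^2$ satisfies $Y(0^+)=\si$ and
\[
Y'=-\frac{4\beta}{\xi}\,\xi^{-4\beta}{\tt p}^2
=-\frac{2\beta}\xi\big(Y+({\tt p}{\tt q})'\big).
\]
In particular $Y\le\si$. Set $\widetilde Y=Y+2\beta{\tt p}{\tt q}/\xi$. Since
$|{\tt p}{\tt q}|/\xi\lesssim\xi^{-\theta/2}Y$, for large $\xi$ we have
$\widetilde Y\approx Y$ and
\[
\widetilde Y'=-\frac{2\beta}\xi Y-\frac{2\beta}{\xi^2}{\tt p}{\tt q}
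=\Big(-\frac{2\beta}\xi+\O\big(\xi^{-1-\theta/2}\big)\Big)\widetilde Y .
\]
Therefore $Y\lesssim\xi^{-2\beta}$ for all $\xi>0$. The lemma follows because
$q(0)\tau_*^\beta=\e h^\beta$.
\end{proof}

Thus a velocity which is $\O(\e)$ at $\tau=h$ has size $\e h^{-\nu}$ at
$\tau=0$. To justify this picture we prescribe $v(0)$ and solve towards $s=1$.
In that direction, the term $g'$ in \eqref{eq:energy} has a favorable sign,
and we only need upper bounds.

\section{Proof of Theorem~\ref{theo:loss}}\label{sec:loss}

\subsection{Modulated energy}
For $\rho,Q\ge0$, set $R=Q^{1/\si}$ and
\[
\G(\rho,Q)=\frac{\rho^{\si+1}}{\si+1}-Q\rho+\Pi(R)
=\int_R^\rho\big(\lambda^\si-R^\si\big)\,d\lambda
\ge\frac\si2(\rho-R)^2\max(\rho,R)^{\si-1}.
\]
Distinguishing the cases $\rho\le2^{1+1/\si}$ and $\rho>2^{1+1/\si}$, we see
that
\begin{equation}\label{eq:coerc}
|\rho-R|\lesssim\G(\rho,Q)^{1/2}+\G(\rho,Q)^{1/(1+\si)}\quad
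\text{if }0\le Q\le2 .
\end{equation}
Let $Q\ge0$ be a smooth function and $U$ a smooth real vector field on
$]0,1]\times\R^n$, both supported in a fixed compact set in $y$. We do not
require $U$ to be a gradient. For a solution $v$ of \eqref{eq:v}, define
\[
H(s)=\frac12\int|Dv|^2+g(s)\int\G(\rho,Q),\qquad D=\nabla-iU .
\]

\begin{lem}\label{lem:mod}
Let $\E_0,\E_1$ be given by \eqref{eq:euler}, in the variables $(s,y)$. Then
\[
H'\le C\int|\nabla U|\big(|Dv|^2+g\G\big)
+C\int\big(|\E_1|+|\nabla^2U|\big)|v||Dv|+g\int|\E_0||\rho-R| ,
\]
where $C$ depends only on $n$.
\end{lem}

\begin{proof}
We have
$H=E-\int U\cdot\bj+\frac12\int\rho|U|^2-g\int Q\rho+g\int\Pi(R)$, and
$d\Pi(R)=R\,dQ$. By \eqref{eq:local} and \eqref{eq:energy},
\begin{align*}
H'={}&g'\int\G-\int\d_sU\cdot(\bj-\rho U)
-\int\nabla U:\RE(\nabla v\otimes\nabla\overline v)
+\frac12\int\bj\cdot\nabla|U|^2\\
&-g\int\Pi(\rho)\DIV U-\frac14\int\nabla\rho\cdot\nabla\DIV U
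-g\int(\rho-R)\d_sQ-g\int\bj\cdot\nabla Q .
\end{align*}
Now use the three identities
\begin{gather*}
\RE(\nabla v\otimes\nabla\overline v)=\RE(Dv\otimes\overline{Dv})
+U\otimes\bj+\bj\otimes U-\rho\,U\otimes U,\\
\Pi(\rho)-\Pi(R)-\si Q(\rho-R)=\si\G\quad;\quad
\int R\,U\cdot\nabla Q=-\int\Pi(R)\DIV U .
\end{gather*}
They give
\begin{align*}
H'={}&g'\int\G-\int\nabla U:\RE(Dv\otimes\overline{Dv})-\si g\int\G\DIV U\\
&-\int\E_1\cdot(\bj-\rho U)-\frac14\int\nabla\rho\cdot\nabla\DIV U
-g\int\E_0\,(\rho-R).
\end{align*}
Finally, $g'\le0$, $\bj-\rho U=\IM(\overline vDv)$ and
$\nabla\rho=2\RE(\overline vDv)$.
\end{proof}

\subsection{One bubble}
Fix smooth functions $\chi,\zeta,\eta$ with values in $[0,1]$ such that:
\begin{itemize}
\item $\chi\in C_c^\infty(\{|z|<1\})$, and $\chi=1$ for $|z|\le1/2$;
\item $\zeta\in C_c^\infty(\{|z|<1/2\})$, and $\zeta=1$ for $|z|\le1/4$;
\item $\eta(\tau)=1$ for $\tau\le1/2$, and $\eta(\tau)=0$ for $\tau\ge1$.
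\end{itemize}
With $(p,q)$ as in Lemma~\ref{lem:ode}, set
\begin{align*}
\widehat Q(\tau,z)&=\eta(\tau)\chi(z)
+\eta\Big(\frac\tau h\Big)\zeta(z)\,p(\tau)\cos\frac{z_1}h,\\
\widehat U(\tau,z)&=\eta\Big(\frac\tau h\Big)\zeta(z)\,q(\tau)
\sin\frac{z_1}h\,\be,\\
\psi(z)&=\chi(z)^{1/2\si}\exp\Big(-iq(0)\zeta(z)\cos\frac{z_1}h\Big).
\end{align*}
The pair $(\widehat Q,\widehat U)$ vanishes for $\tau\ge1$. Since $2\si<1$,
$\psi$ is of class $C^1$. Since $\nu<1$,
\begin{equation}\label{eq:prepared}
|\psi|^{2\si}=\widehat Q(0)\quad;\quad
\big\|\big(h\nabla-i\widehat U(0)\big)\psi\big\|_{L^2}\lesssim h+hq(0)
\lesssim1 .
\end{equation}

\begin{lem}\label{lem:bubble}
For $\e$ small enough and $h\le1/2$, we have $0\le\widehat Q\le2$ and
\[
\int_0^1\|\nabla\widehat U\|_{L^\infty}\,d\tau\lesssim\e\quad;\quad
\int_0^1f(\tau)\,d\tau\lesssim1,
\]
where
$f=\|\E_1(\widehat Q,\widehat U)\|_{L^\infty}
+h\|\nabla^2\widehat U\|_{L^\infty}
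+\tau^{-2\beta}\|\E_0(\widehat Q,\widehat U)\|_{L^\infty}$.
\end{lem}

\begin{proof}
Let $W(\tau)=\e(h/\tau)^\beta$ for $\tau\le h$, and $W=0$ otherwise. On the
support of the oscillating terms, $\tau\le h$ and $\eta(\tau)\chi=1$. There,
Lemma~\ref{lem:ode} gives $|q|+\tau^{-2\beta}|p|\lesssim W$, hence
$|p|\lesssim\e$. This proves the bounds on $\widehat Q$, and
\[
|\nabla\widehat U|+h|\nabla^2\widehat U|\lesssim W/h .
\]
In $\E_0$ and $\E_1$, the linear terms in which the derivative falls on $p$,
on $q$ or on a trigonometric factor cancel, by \eqref{eq:pq}. The remaining
terms are quadratic, or contain a derivative of a cut-off function. So
\[
|\E_1|\lesssim\tau^{-4\beta}+\frac{W+W^2}h\quad;\quad
|\E_0|\lesssim1+W+\tau^{2\beta}\,\frac{W+W^2}h .
\]
As $\tau^{-2\beta}W\le\tau^{-4\beta}+W^2$, we get
$f\lesssim\tau^{-4\beta}+(W+W^2)/h$ on $]0,1]$. We conclude since $4\beta<1$,
$\int W\lesssim\e h$ and $\int W^2\lesssim\e^2h$.
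\end{proof}

\subsection{Superposition}
Take
\[
\e_j=2^{-j},\qquad h_j=2^{-j^2},\qquad j\ge j_0 .
\]
An index $j$ will indicate the corresponding parameters \eqref{eq:param} and
functions. We have $\sum r_j<\infty$. So for $j_0$ large, we can choose
pairwise disjoint balls $B_j=B(y_j,r_j)$ inside the unit ball. Define
\[
\varphi_N(y)=\sum_{j=j_0}^NA_j\psi_j\Big(\frac{y-y_j}{r_j}\Big)\in\Sigma .
\]
By \eqref{eq:rel}, $A_j^2r_j^n\le\e_j^2$. Hence
$\|\varphi_N\|_{L^2}\lesssim2^{-j_0}$, and $\varphi_N$ converges in $L^2$ to a
compactly supported function $\varphi$.

\begin{prop}\label{prop:exist}
Let $\alpha=\si/(1+\si)$. For $j_0$ large, there is a solution $v$ of
\eqref{eq:v} such that $v(0)=\varphi$ and
$\|v(1)\|_\Sigma^2\le C2^{-\alpha j_0}$, with $C$ independent of $j_0$.
\end{prop}

\begin{proof}
Fix $N$. The implicit constants below are independent of $j$, $j_0$ and $N$.
We use the modulated energy associated with
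\[
Q=\sum_{j=j_0}^NA_j^{2\si}\,\widehat Q_j\Big(\frac s{T_j},\frac{y-y_j}{r_j}\Big)
\quad;\quad
U=\sum_{j=j_0}^Nk_j\,\widehat U_j\Big(\frac s{T_j},\frac{y-y_j}{r_j}\Big).
\]

\noindent\emph{Initial time.} By \eqref{eq:rel} and \eqref{eq:prepared},
\[
\lim_{s\to0}\|(\nabla-iU(s))\varphi_N\|_{L^2}^2\lesssim\sum_{j\ge j_0}\e_j^2 .
\]
For $N$ fixed, $Q(s)=|\varphi_N|^{2\si}+\O(s)$ uniformly in $y$. So
$\int\G(|\varphi_N|^2,Q(s))=\O(s)$, while $sg(s)\to0$. We can thus pick
$0<s_N\le1/N$ such that the solution $v_N$ with $v_N(s_N)=\varphi_N$ satisfies
$H(s_N)\lesssim4^{-j_0}$.

\smallskip
\noindent\emph{Mass in one ball.} Let $s$ be a time at which $H(s)\le1$, and
let $j$ be such that $\tau:=s/T_j\le1$. By \eqref{eq:rel},
$g(s)A_j^{2\si}=k_j^2\tau^{-4\beta}$. Therefore
\[
\frac1{|B_j|}\int_{B_j}\frac{\G(\rho,Q)}{A_j^{2\si+2}}
\lesssim\frac{1}{g(s)A_j^{2\si+2}r_j^n}=\frac{\tau^{4\beta}}{\e_j^2}.
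\]
We apply \eqref{eq:coerc} to $(\rho/A_j^2,Q/A_j^{2\si})$, then Jensen's
inequality. Since $\frac12<\frac1{1+\si}<1$ and $\tau,\e_j\le1$, this gives
\begin{equation}\label{eq:mass1}
k_j^2\int_{B_j}|\rho-R|\lesssim
\e_j^2\bigg(\frac{\tau^{2\beta}}{\e_j}
+\Big(\frac{\tau^{4\beta}}{\e_j^2}\Big)^{\frac1{1+\si}}\bigg)
\lesssim\e_j^{2\alpha}\tau^{2\beta}.
\end{equation}
As $k_j^2\int_{B_j}R\lesssim\e_j^2$, we also have
\begin{equation}\label{eq:mass2}
k_j\|v_N(s)\|_{L^2(B_j)}\lesssim\e_j^\alpha .
\end{equation}

\smallskip
\noindent\emph{Energy estimate.} On $B_j$, \eqref{eq:param} and
\eqref{eq:rel} yield
\begin{gather*}
\nabla U=\frac1{T_j}\nabla\widehat U_j,\qquad
\nabla^2U=\frac{k_j}{T_j}\,h_j\nabla^2\widehat U_j,\\
\E_1(Q,U)=\frac{k_j}{T_j}\,\E_1(\widehat Q_j,\widehat U_j),\qquad
g(s)\E_0(Q,U)=\frac{k_j^2}{T_j}\,\tau^{-4\beta}\E_0(\widehat Q_j,\widehat U_j).
\end{gather*}
These quantities vanish on $B_j$ when $s\ge T_j$, and they vanish outside the
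balls. As long as $H\le1$, Lemma~\ref{lem:mod}, \eqref{eq:mass1} and
\eqref{eq:mass2} therefore imply
\[
H'(s)\lesssim\sum_{j=j_0}^N\frac1{T_j}
\Big(\|\nabla\widehat U_j(s/T_j)\|_{L^\infty}+\e_j^\alpha f_j(s/T_j)\Big).
\]
By Lemma~\ref{lem:bubble}, the integral of the right hand side over $]0,1]$ is
$\O(2^{-\alpha j_0})$. For $j_0$ large, a continuity argument gives
$H\lesssim2^{-\alpha j_0}$ on $[s_N,1]$.

At $s=1$, $Q$ and $U$ vanish, so $E(1)=H(1)\lesssim2^{-\alpha j_0}$. Moreover,
$\|y\varphi_N\|_{L^2}\le\|\varphi_N\|_{L^2}\lesssim2^{-j_0}$. The conservation
of mass and \eqref{eq:apriori} now give
$\|v_N(1)\|_\Sigma^2\lesssim2^{-\alpha j_0}$. Lemma~\ref{lem:compact} completes
the proof.
\end{proof}

\subsection{Regularity of the final state}
Let $u$ correspond, through \eqref{eq:conf}, to the solution given by
Proposition~\ref{prop:exist}. For $j_0$ large, $\|u_0\|_\Sigma\le\delta$. The
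asymptotic state is given by $\mathcal Fu_+=\overline\varphi$.

Suppose that $|x|^mu_+\in L^2$ for some $0<m\le1$. Then $\varphi\in H^m$, so
\begin{equation}\label{eq:transl}
\|\varphi(\cdot+\ell\be)-\varphi\|_{L^2}\lesssim\ell^m,\quad\forall\ell>0 .
\end{equation}
Let $b_j=q_j(0)=\e_jh_j^{-\nu}$, which goes to infinity. For $j$ large and
$|z|\le1/8$, we have $|\psi_j(z)|=1$ and
\[
\psi_j\Big(z+\frac{h_j}{b_j}\be\Big)
=\psi_j(z)\exp\Big(i\sin\frac{z_1}{h_j}+\O(b_j^{-1})\Big).
\]
The integral of $|e^{i\sin(z_1/h_j)}-1|^2$ over $\{|z|\le1/8\}$ has a positive
limit. Taking $\ell=r_jh_j/b_j=(k_jb_j)^{-1}$ in \eqref{eq:transl}, we obtain
\begin{equation}\label{eq:contra}
\frac{\e_j}{k_j}=A_jr_j^{n/2}\lesssim(k_jb_j)^{-m}.
\end{equation}
By \eqref{eq:param}, $k_j=h_j^{-2/(\si\kappa)}\e_j^{-2/\kappa}$. So as
$j\to\infty$, we have $\e_j=k_j^{o(1)}$ and
\[
b_j=k_j^{\nu\si\kappa/2+o(1)}=k_j^{\gamma+o(1)} .
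\]
Thus \eqref{eq:contra} forces $m(1+\gamma)\le1$. This proves that
$|x|^mu_+\notin L^2$ for $\frac1{1+\gamma}<m\le1$, hence also for $m>1$.

The divergence of $\||x|^me^{-i\frac t2\Delta}u(t)\|_{L^2}$ follows from
\eqref{eq:scatt} and Fatou's lemma. For $m=1$, this norm equals
$\|(x+it\nabla)u(t)\|_{L^2}$. Theorem~\ref{theo:loss} is proved.

\section{Proof of Theorem~\ref{theo:wave}}\label{sec:wave}

\subsection{Reduction}
Note that $m<2$, since $(n+2)\si>1$. The map
$u_+\mapsto\overline{\mathcal Fu_+}$ is a homeomorphism from $\Sigma^m$ onto
$X=\{\varphi\in H^m\,;\,y\varphi\in L^2\}$. For $M\in\N$, let
\[
X_M=\big\{\varphi\in X\ ;\ \varphi=v(0)\text{ for some solution $v$ with }
\|v(1)\|_\Sigma\le M\big\}.
\]
This set is closed, by Lemma~\ref{lem:compact}. By Baire's theorem, it suffices
to show that it has empty interior. The next lemma is proved in the appendix.

\begin{lem}\label{lem:app}
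There is a set $\mathcal D\subset C_c^\infty(\R^n)$, dense in $X$, with the
following property. For $\varphi\in\mathcal D$ and $N\ge1$, there is a finite
sum $V(s,y)=\varphi(y)+\sum_{\lambda>0}s^\lambda V_\lambda(y)$, with
$V_\lambda$ smooth and supported in $\operatorname{supp}\varphi$, such that
\[
\mathcal R:=i\d_sV+\frac12\Delta V-gF(V)\quad\text{satisfies}\quad
\|\mathcal R(s)\|_{L^\infty}\lesssim s^N,\quad0<s\le1 .
\]
\end{lem}

Suppose that $X_M$ contains a ball. We may take its center $\varphi$ in
$\mathcal D$. Fix $N$ such that
\begin{equation}\label{eq:N}
m(n+2)\si+\frac{m\theta}N<2,
\end{equation}
and let $V$ be given by Lemma~\ref{lem:app}. Fix a non-zero
$b\in C_c^\infty(\R^n)$, small enough to have
\[
\varphi+w_0\in X_M\quad\text{for all }0<r\le1,\quad\text{where }
w_0(y)=r^{m-\frac n2}\,b\Big(\frac yr\Big).
\]
Here $r$ is a free parameter, which will go to zero. Constants may depend on
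$M$, $\varphi$, $N$ and $b$, but not on $r$.

Let $v$ be a solution with $v(0)=\varphi+w_0$ and $\|v(1)\|_\Sigma\le M$. Then
$w=v-V$ solves
\begin{equation}\label{eq:w}
i\d_sw+\frac12\Delta w=g\,\mathcal N-\mathcal R,\qquad
\mathcal N=F(V+w)-F(V),
\end{equation}
and $w(s)\to w_0$ in $L^2$ as $s\to0$. By \eqref{eq:apriori},
\begin{equation}\label{eq:wbound}
\|\nabla w(s)\|_{L^2}\lesssim s^{\frac\theta2-1}\quad;\quad
\|yw(s)\|_{L^2}\lesssim1 .
\end{equation}
We shall see that the pressure gives $w$ more outgoing momentum than
\eqref{eq:wbound} allows.

\subsection{Mass of the perturbation}
Since $2\si<1$ and $V$ is bounded, distinguishing the cases $|w|\le|V|$ and
$|w|>|V|$ gives
\begin{equation}\label{eq:point}
|\mathcal N-F(w)|\lesssim|V|^{2\si}|w|\lesssim|w| .
\end{equation}
In particular $|\IM(\mathcal N\overline w)|\lesssim|w|^2$, and
$\big|\frac d{ds}\|w\|_{L^2}\big|\lesssim g\|w\|_{L^2}+s^N$. Let
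$s_1=r^{m/N}$, so that $s_1^{N+1}=o(r^m)$. For $r$ small, Gronwall's lemma
yields
\begin{equation}\label{eq:wmass}
\|w(s)\|_{L^2}\approx r^m\quad\text{and}\quad
\|\mathcal R(s)\|_{L^2}\lesssim r^m,\qquad0<s\le s_1 .
\end{equation}

\subsection{A Morawetz estimate}
Let $a(y)=(r^2+|y|^2)^{1/2}$. This function is convex, $|\nabla a|\le1$, and
$\frac{n-1}a\le\Delta a\le\frac nr$. Since $n\ge3$,
\[
\Delta^2a=-\frac{(n-1)(n-3)}{a^3}-\frac{6(n-3)r^2}{a^5}-\frac{15r^4}{a^7}\le0 .
\]
Set $\mathcal M(s)=\IM\int\overline w\,\nabla a\cdot\nabla w$. With
$S=g\mathcal N-\mathcal R$, the momentum identity for \eqref{eq:w} is
\[
\mathcal M'=\int\nabla^2a:\RE(\nabla w\otimes\nabla\overline w)
-\frac14\int|w|^2\Delta^2a
+\RE\int S\,\big(2\nabla a\cdot\nabla\overline w+\overline w\Delta a\big).
\]
The last integral is locally integrable in $s>0$, thanks to the Strichartz
bound for $v$ in $W^{1,2\si+2}$. The first two terms are non-negative.

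To treat the third, introduce
\[
\Gamma=\frac{|V+w|^{2\si+2}-|V|^{2\si+2}}{2\si+2}-\RE\big(F(V)\overline w\big)
=\int_0^1\RE\big((F(V+\lambda w)-F(V))\overline w\big)\,d\lambda .
\]
From \eqref{eq:point},
\[
\RE(\mathcal N\overline w)-2\Gamma=\frac\si{\si+1}|w|^{2\si+2}+\O(|w|^2).
\]
The real differential $dF$ is symmetric, and H\"older continuous of order
$2\si$. Hence
\[
\nabla\Gamma-\RE(\mathcal N\nabla\overline w)
=\RE\big((\mathcal N-dF(V)w)\nabla\overline V\big)
=\O\big(|w|^{1+2\si}|\nabla V|\big).
\]
We integrate $\nabla a\cdot\nabla\Gamma$ by parts. Since $\nabla V$ is bounded
with fixed compact support, we get, for some $c>0$,
\begin{align*}
\mathcal M'\ge{}&cg\int\frac{|w|^{2\si+2}}a
-Cg\Big(\frac{\|w\|_{L^2}^2}r+\|w\|_{L^2}^{1+2\si}\Big)\\
&-C\|\mathcal R\|_{L^2}\Big(\|\nabla w\|_{L^2}+\frac{\|w\|_{L^2}}r\Big).
\end{align*}
By \eqref{eq:wbound}, \eqref{eq:wmass} and $m\ge1$, the negative terms are
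$\O(g(s)r^m)$ on $]0,s_1]$. Also
$\mathcal M(s_1)\lesssim r^ms_1^{\theta/2-1}\le r^m/s_1$. Therefore
\begin{equation}\label{eq:mor}
\mathcal M(s)+c\int_s^{s_1}g(s')\int\frac{|w(s')|^{2\si+2}}a\,dy\,ds'
\le C\frac{r^m}{s_1},\qquad0<s\le s_1 .
\end{equation}

\subsection{Conclusion}
Let $I(s)=\int a|w|^2$. By \eqref{eq:wbound} and the convergence of $w$ in
$L^2$, we have $I(0^+)=\int a|w_0|^2\lesssim r^{2m+1}$. The weight $a$ is
bounded on the support of $\mathcal R$, so \eqref{eq:w}, \eqref{eq:point} and
\eqref{eq:wmass} give
\begin{equation}\label{eq:I}
I'\le\mathcal M+CgI+Cr^{2m},\qquad0<s\le s_1 .
\end{equation}
Set $s_2=r^{m+1}s_1$. By \eqref{eq:mor} and Gronwall's lemma,
$I\lesssim r^{2m+1}$ on $]0,s_2]$. In view of \eqref{eq:wmass}, on this
interval at least half of the mass of $w$ lies in $\{a\le C_1r\}$, for some
constant $C_1$. H\"older's inequality then yields
\[
\int\frac{|w(s)|^{2\si+2}}a\gtrsim r^{2m(\si+1)-\theta-1},\qquad0<s\le s_2 .
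\]
We insert this bound into \eqref{eq:mor}, for $s'\in[s_2/2,s_2]$:
\[
\mathcal M(s)\le C\frac{r^m}{s_1}-c\,s_2^{\theta-1}r^{2m(\si+1)-\theta-1},
\qquad0<s\le\frac{s_2}2 .
\]
Integrating \eqref{eq:I} over $]0,s_2/2]$, we arrive at
\[
0\le I\Big(\frac{s_2}2\Big)\le Cr^{2m+1}-c\,s_2^\theta\,r^{2m(\si+1)-\theta-1}
=r^{2m+1}\Big(C-c\,r^{m(n+2)\si+\frac{m\theta}N-2}\Big).
\]
By \eqref{eq:N}, the right hand side is negative for small $r$. This
contradiction proves Theorem~\ref{theo:wave}.

\appendix
\section{Approximate solutions near $s=0$}

We prove Lemma~\ref{lem:app}. The difficulty is that $F$ is not smooth at the
origin. In \cite{CN} it is avoided by working with functions which do not
vanish. We need a dense class, so we allow zeros of infinite order. Let
$\mathcal D$ be the set of $\varphi\in C_c^\infty(\R^n)$ such that
\begin{equation}\label{eq:flat}
|\nabla^l\varphi|\le C_{l,\delta}|\varphi|^{1-\delta},\quad
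\forall l\in\N,\ \forall\delta\in\,]0,1[ .
\end{equation}

\subsection{Density}
Let $\Theta(\xi)=e^{-1/(\xi-1)}$ for $\xi>1$, and $\Theta(\xi)=0$ otherwise.
This function satisfies \eqref{eq:flat}. Since $C_c^\infty$ is dense in $X$, it
suffices to approximate a given $f\in C_c^\infty$.

For $L$ large, $\chi_1(y)=\Theta(L-|y|^2)$ belongs to $\mathcal D$ and is
positive on the support of $f$. So $f=\chi_1f_1$ with $f_1$ smooth. By Sard's
theorem, after subtracting an arbitrarily small constant from $f_1$, we may
assume that $0$ is a regular value of $f_1:\R^n\to\mathbb C$. For $\mu>0$, set
\[
\varphi_\mu=\chi_1\,\Theta\big(|f_1|^2/\mu^2\big)f_1 .
\]
Since $|f_1|\ge\mu$ on its support, $\varphi_\mu\in\mathcal D$. Moreover,
$\chi_1f_1-\varphi_\mu=\chi_1\,\mu\Psi(f_1/\mu)$, where
$\Psi(z)=(1-\Theta(|z|^2))z$ satisfies
$|\nabla^l\Psi(z)|\lesssim(1+|z|)^{-1-l}$.

This difference goes to zero uniformly as $\mu\to0$. Its second derivatives
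are bounded by $C+C\mu^{-1}(1+|f_1|/\mu)^{-3}$. Near each zero of $f_1$, the
functions $\RE f_1$ and $\IM f_1$ are part of a coordinate system, so this
quantity is bounded in $L^2(\operatorname{supp}\chi_1)$, uniformly in $\mu$.
Since $m<2$, interpolation gives $\varphi_\mu\to\chi_1f_1$ in $H^m$. The
supports lie in a fixed compact set, so the convergence holds in $X$.

\subsection{Expansion}
Let $\varphi\in\mathcal D$ and $\Omega=\{\varphi\ne0\}$. Denote by $\mathcal A$
the set of $P\in C^\infty(\Omega)$ such that
$|\nabla^lP|\le C_{l,\delta}|\varphi|^{-\delta}$ for all $l\in\N$ and
$\delta>0$. This is an algebra, stable under conjugation and differentiation.
By \eqref{eq:flat}, it contains $|\varphi|^{2\si}$ and the components of
$\nabla^l\varphi/\varphi$.

For $P\in\mathcal A$, every derivative of $\varphi P$ lies in
$\varphi\mathcal A$, and is therefore $\O(|\varphi|^{1/2})$. By
\eqref{eq:flat}, $\varphi$ vanishes to infinite order outside $\Omega$. So
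$\varphi P$, extended by zero, belongs to $C_c^\infty(\R^n)$.

Choose an integer $K$ with $(K+1)(\theta-1)\ge N+1$. Let $P_K(Z)$ be the Taylor
polynomial of degree $K$ of $F(1+Z)$ at $Z=0$, in the variables
$(Z,\overline Z)$. Since $K+1\ge2>1+2\si$,
\begin{equation}\label{eq:taylor}
|F(1+Z)-P_K(Z)|\lesssim|Z|^{K+1},\quad\forall Z\in\mathbb C .
\end{equation}
The set $\Lambda=\{l+l'(\theta-1)\,;\,l,l'\in\N\}\setminus\{0\}$ is locally
finite, with least element $\theta-1$. We seek
\[
V=\varphi(1+Z),\qquad
Z=\sum_{\lambda\in\Lambda,\ \lambda\le N+1}s^\lambda Z_\lambda,\quad
Z_\lambda\in\mathcal A .
\]
The expression
\[
i\d_sZ+\frac{\Delta(\varphi(1+Z))}{2\varphi}-s^{\theta-2}|\varphi|^{2\si}P_K(Z)
\]
is a finite sum of terms $s^{\lambda-1}C_\lambda$, with $\lambda\in\Lambda$ and
$C_\lambda\in\mathcal A$. For $\lambda\le N+1$, the difference
$C_\lambda-i\lambda Z_\lambda$ involves only the $Z_{\lambda'}$ with
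$\lambda'<\lambda$. We can thus choose the $Z_\lambda$ recursively so that
$C_\lambda=0$ for $\lambda\le N+1$. By \eqref{eq:taylor},
\[
|\mathcal R|\lesssim\sum_{\lambda>N+1}s^{\lambda-1}|\varphi C_\lambda|
+s^{\theta-2}|\varphi|^{1+2\si}|Z|^{K+1}
\lesssim s^N+s^{\theta-2+(K+1)(\theta-1)}\lesssim s^N .
\]
This completes the proof of Lemma~\ref{lem:app}.

\end{document}
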